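\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}

\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\K{\mathbb{K}}
\def\cH{\mathcal{H}}
\def\cS{\mathcal{S}}
\def\cL{\mathcal{L}}
\def\ca{c_{\rm area}}
\def\eps{\epsilon}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Volumes of strata beyond all orders]{Volumes and Siegel-Veech constants of strata of abelian differentials beyond all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Translation surfaces, Masur-Veech volumes, Hodge integrals, Borel summation}
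\subjclass[2020]{32G15, 14H15, 30F30, 40G10, 41A60}

\begin{abstract}
A. Sauvaget expressed the volumes and Siegel-Veech constants of the strata $\cH(2g-2)$ through Hodge integrals, and deduced that they have asymptotic expansions in powers of $1/g$. We extend his formula to all strata and use it to go beyond all orders in $1/g$.

We obtain expansions with error $O(g^{-1/2}4^{-g})$, uniformly over all strata. We prove that Sauvaget's series diverge, with $r$-th coefficient of order $r!/(\log 4)^r$. Finally we show that the divergent series still determine the volumes exactly: the volume of any stratum of genus $g\geq 2$ is an absolutely convergent series of their Borel sums.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Volumes and Siegel-Veech constants}

Let $g,n\geq 1$, and let $\mu=(m_1,\ldots,m_n)$ be a vector of non-negative integers with sum $|\mu|=2g-2$. The stratum $\cH(\mu)$ parametrizes abelian differentials with labelled zeros of orders $m_i$. We write ${\rm Vol}(\mu)$ for its Masur-Veech volume and $\ca(\mu)$ for its area Siegel-Veech constant. The normalization is that of~\cite{CMSZ}, so ${\rm Vol}(0)=\pi^2/3$ and ${\rm Vol}(1,1)=\pi^4/135$. If the stratum is disconnected, the volumes of the components are added and their constants are averaged with respect to volume. We set $N=N(\mu)=2g-2+n$ and
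$$
v(\mu)={\rm Vol}(\mu)\prod_{i=1}^n(m_i+1),\qquad a(\mu)=\frac{(N-1)!}{2(2\pi)^{2g}}\,v(\mu),\qquad d(\mu)=4\pi^2\ca(\mu)\,a(\mu).
$$
These numbers are $0$ by convention if $|\mu|$ is odd. For a set $I$ of indices, $\mu_I$ is the corresponding subvector. The letter $\eps$ always denotes a formal variable with $\eps^2=0$.

\subsection{Minimal strata and Hodge integrals}

Let
$$
\cS(t)=\frac{t/2}{\sin(t/2)}=\sum_{g\geq 0}b_gt^{2g}.
$$
For $g>0$, $b_g$ is the Hodge integral $\int_{\overline{\mathcal{M}}_{g,1}}\lambda_g\psi_1^{2g-2}$. The main theorem of Sauvaget~\cite[Theorem 1.6]{Sau} can be written as
\begin{equation}\label{sau}
\frac{1}{(2g)!}[t^{2g}]\Big(1+\sum_{h>0}(2h-1)\,(a+\eps d)(2h-2)\,t^{2h}\Big)^{2g}=b_g+\frac{\eps}{2}\,b_{g-1}.
\end{equation}
The assumption on the area metric made in~\cite{Sau} is no longer needed (see~\cite{CMSZ,CoMZ}). Sauvaget deduced from~\eqref{sau} that $v(2g-2)$ and $\ca(2g-2)$ have expansions in powers of $1/g$, with error $O(g^{-R})$ for each fixed $R$~\cite[Theorem 1.9]{Sau}. Chen, M\"oller and Zagier had obtained such expansions for the principal strata~\cite{CMZ}.

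The uniform limits $v(\mu)\to 4$ and $\ca(\mu)\to 1/2$ were then proved by Aggarwal~\cite{Agg1,Agg2}. Chen, M\"oller, Sauvaget and Zagier found the next terms, with error $O(g^{-2})$~\cite{CMSZ}. Later Sauvaget obtained an expansion of $v(\mu)$ with error $O(g^{-R})$, for fixed $R$ and uniformly over the strata with all $m_i\geq R-1$~\cite{Sau2}.

\subsection{Statement of the results}

We use variables $t_1,t_2,\ldots$, and we write $\partial_k=\partial/\partial t_k$, $F_k=\partial_kF$ and $F_{kl}=\partial_k\partial_lF$. Let
\begin{equation}\label{defX}
F=\sum_{n\geq 1}\frac{1}{n!}\sum_{m_1,\ldots,m_n}a(\mu)\prod_{i=1}^nt_{m_i+1},\qquad X=\frac1z-\sum_{k\geq 1}t_kz^{-k}+\sum_{k\geq 1}kF_kz^k.
\end{equation}
Our starting point is the following extension of~\eqref{sau} to all strata.

\begin{theorem}\label{th:identity}
For all $i\geq 1$ we have
$$
\frac{1}{i!}[z^0]X^i=[t^i]\cS(t).
$$
The same holds with $a+\eps d$ in place of $a$ and $(1+\eps t^2/2)\cS(t)$ in place of $\cS(t)$. These equations determine all volumes and Siegel-Veech constants.
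\end{theorem}

Setting all $t_k$ to $0$ gives back~\eqref{sau}. We solve these equations in closed form, as a sum over trees, in Corollary~\ref{cor:trees}.

\subsection{Asymptotic behavior for large genera}

For $g\geq 2$ and $0\leq s\leq g-1$ we define
\begin{equation}\label{defU}
U_s(\mu)=\sum_{\ell\geq 0}\frac{(-1)^\ell}{2^\ell\,\ell!}\sum\frac{(N-1-N_1-\cdots-N_\ell)!}{(N-1)!}\prod_{i=1}^\ell p_i\,(N_i-1)!\;v(p_i-1,\mu_{I_i}).
\end{equation}
The inner sum is over odd positive integers $s_1,\ldots,s_\ell$ with sum $s$ and over disjoint, possibly empty, subsets $I_1,\ldots,I_\ell$ of $\{1,\ldots,n\}$. We have put $N_i=s_i+\#I_i$ and $p_i=s_i-|\mu_{I_i}|$, and we require $p_i>0$. Thus $U_0=1$, and $U_s$ only involves strata of genus at most $(s+1)/2$. Let $U'_s(\mu)$ be the same sum with each term multiplied by $2\sum_i\ca(p_i-1,\mu_{I_i})$. Finally $\sum_s^*$ denotes a sum over $0\leq s\leq g-1$ whose last term is halved.

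\begin{theorem}\label{th:uniform}
For all strata of genus $g\geq 2$, we have $|U_s|+|U'_s|=O\big(\binom{2g-3}{s}^{-1}\big)$ and
\begin{align*}
\tfrac14\,v(\mu)&=\sum\nolimits_s^*U_s(\mu)-4^{-g}+O\big(g^{-1/2}4^{-g}\big),\\
\tfrac12\,\ca(\mu)\,v(\mu)&=\sum\nolimits_s^*\big(U_s(\mu)+U'_s(\mu)\big)-4^{1-g}+O\big(g^{-1/2}4^{-g}\big).
\end{align*}
All implied constants are absolute.
\end{theorem}

So the expansion may be truncated at any order up to $g-1$, and the first exponentially small correction is the same for all strata. When the zeros have large orders, all the sets $I_i$ in~\eqref{defU} are empty, and we get the following.

\begin{corollary}\label{cor:large}
Define $\sum_sE_su^s=\exp\big(-\frac12\sum_{h>0}(2h-1)!\,v(2h-2)\,u^{2h-1}\big)$. If $1\leq R\leq g-1$ and all $m_i\geq R-1$, then, with an absolute implied constant,
$$
\frac{v(\mu)}{4}=\sum_{s<R}\frac{E_s}{(N-1)(N-2)\cdots(N-s)}+O\bigg(\sum_{s=R}^{g-1}\binom{2g-3}{s}^{-1}\bigg).
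$$
\end{corollary}

In particular the expansion of~\cite{Sau2} depends on $g$ and $n$ only through $N$.

We now fix a vector $\nu=(m_2,\ldots,m_n)$, possibly empty, and consider the strata
\begin{equation}\label{family}
\mu=(k-1,\nu),\qquad k=2g-1-|\nu|.
\end{equation}
By Theorem~\ref{th:uniform} there are asymptotic expansions
$$
\frac{v(\mu)}{4}\sim\sum_{r\geq 0}\frac{c_r(\pi^2)}{g^r},\qquad \ca(\mu)\sim\sum_{r\geq 0}\frac{c'_r}{g^r},
$$
where the $c_r$ are uniquely determined polynomials with rational coefficients, depending on $\nu$. For $\nu=\emptyset$ these are the series of~\cite{Sau}.

\begin{theorem}\label{th:diverge}
For every $\nu$, both series diverge. More precisely, as $r\to\infty$,
$$
c_r(\pi^2)=-\frac{2\,r!}{(\log 4)^{r+1}}\big(1+O(1/r)\big),\qquad c'_r=-\frac{r!}{(\log 4)^{r+1}}\big(1+O(1/r)\big).
$$
\end{theorem}

Let $\gamma$ be the path $\tau\mapsto 2\log(1+i\tau)$, $\tau\geq 0$. It starts at $0$ and passes above $\log 4$. Suppose that $B(\zeta)=\sum_{r\geq 1}u_r\zeta^{r-1}/(r-1)!$ converges near $0$ and continues analytically along $\gamma$. The {\em Borel sum} of $\sum_r u_rg^{-r}$ is then $u_0+\int_\gamma e^{-g\zeta}B(\zeta)d\zeta$, provided that this integral converges. We also define the polynomials
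$$
\kappa_j(k)=\sum_{l=1}^j(-1)^{j-l}\binom{j-1}{l-1}\frac{(2\pi ik)^{l-1}}{l!},\qquad\text{so that }\ \kappa_1=1,\ \ \kappa_2=\pi ik-1 .
$$
Our main result turns the asymptotic expansion into an equality.

\begin{theorem}\label{th:exact}
Let $\mu=(k-1,\nu)$ with $k\geq 2$. For every $j\geq 1$, the series $\sum_rc_r(j^2\pi^2)g^{-r}$ has a Borel sum $W_j(g)$, and
\begin{equation}\label{exact}
v(\mu)=4\re\sum_{j=1}^\infty\frac{\kappa_j(k)}{j^{2g}}\,W_j(g).
\end{equation}
This series converges absolutely. For fixed $\nu$ and $J$, the sum of its terms with $j>J$ is $O\big(g^J(J+1)^{-2g}\big)$.
\end{theorem}

Every stratum of genus at least $2$ has this form. Section~\ref{sec:compl} gives convergent series for the Siegel-Veech constants and for the volumes of all connected components.

\subsection{Some comments on the results}

Formula~\eqref{exact} is related to the expansion of~\cite{Sau} much as Rademacher's series is related to the asymptotics of the partition function. It comes from an integral representation in terms of the digamma function $\psi=\Gamma'/\Gamma$. For the minimal strata, with $k=2g-1$, this representation is
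\begin{equation}\label{intmin}
a(2g-2)=\frac{2}{\pi k^2}\int_0^\infty e^{k\re\psi(1/2+ix)}\sin\Big(\frac{k\pi}{e^{2\pi x}+1}\Big)dx .
\end{equation}
The estimate of the tail in Theorem~\ref{th:exact} is not claimed to be uniform in $\nu$; our uniform statement is Theorem~\ref{th:uniform}. The terms of the series in Section~\ref{sec:compl} are explicit integrals, and we do not identify them with Borel sums.

Our geometric input is~\eqref{sau} and the recursions of~\cite{CMSZ}. We read the latter as the dispersionless KP hierarchy, for which $zX$ plays the role of the Orlov-Schulman function (see~\cite{TT}). Integrable hierarchies also appear for residueless differentials~\cite{BRZ} and for quadratic differentials~\cite{MP}. Isolating the largest factor in a product of divergent series is the method of Bender~\cite{Ben}, already used in~\cite{Sau}; see also the appendix of~\cite{CMZ}. Borel transforms were applied to the large genus asymptotics of $\psi$-integrals in~\cite{EGGGL}. Formula~\eqref{sau} has been refined in other directions, by number of cylinders~\cite{Yak} and by spin parity~\cite{CMSZ,BPV}.

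\begin{remark}
We have $E_1=-\pi^2/6$ and $E_2=\pi^4/72$. Hence
$$
\frac{2g-1}{4}{\rm Vol}(2g-2)=1-\frac{\pi^2}{12g}-\frac{24\pi^2-\pi^4}{288g^2}+O(g^{-3}).
$$
The prefactor and the last sign differ from those printed in the preprint version of~\cite{Sau}. Our second order term also differs from the one printed in the preprint version of~\cite{Sau2}.
\end{remark}

\subsection{Plan of the paper}

Section~\ref{sec:formal} is algebraic. It contains the proof of Theorem~\ref{th:identity} and two formulas for the solution of its equations. The first, a sum over trees, gives Theorems~\ref{th:uniform} and~\ref{th:diverge} in Section~\ref{sec:asympt}. The second, a formal residue, gives Theorem~\ref{th:exact} in Section~\ref{sec:sum}.

\section{Volumes of all strata and Hodge integrals}\label{sec:formal}

Let $\K$ be a commutative $\Q$-algebra. We work in $\mathcal R=\K((z))[[t_1,t_2,\ldots]]$, and we write $\Res f\,dz=[z^{-1}]f$. Any $X$ of the form~\eqref{defX} is invertible in $\mathcal R$, the series $\log(zX)$ is well defined, and
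\begin{equation}\label{res}
\Res X^i\,dX=-\delta_{i,-1}\qquad(i\in\mathbb Z).
\end{equation}

\begin{lemma}\label{lem:unique}
For $r\geq 1$, let $\varphi_r\in\mathcal R$ be such that the lowest term of $\varphi_r|_{t=0}$ is a non-zero rational multiple of $z^{-r}$. If $Z\in\mathcal R$ contains only positive powers of $z$ and $[z^0]\varphi_rZ=0$ for all $r$, then $Z=0$.

In particular, if $X$ and $X'$ are of the form~\eqref{defX} and $[z^0]X^i=[z^0]X'^i$ for all $i\geq 1$, then $X=X'$.
\end{lemma}

\begin{proof}
If $Z\neq 0$, choose a monomial in the $t_k$ of minimal degree that occurs in $Z$, and let $z^r$ be the lowest power of $z$ in its coefficient. This monomial then occurs in $[z^0]\varphi_rZ$. For the second claim take $Z=X-X'$ and $\varphi_r=\sum_{l=0}^rX^lX'^{r-l}$.
\end{proof}

\subsection{The volume recursion}

For $n\geq 2$, Theorem 1.2 of~\cite{CMSZ} reads in our normalization
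\begin{equation}\label{rec}
a(\mu)=\sum_{\ell\geq 1}\frac1\ell\sum\ \prod_{i=1}^\ell N(\mu^i)\,a(\mu^i),\qquad \mu^i=(k_i+k'_i-2,\mu_{I_i}).
\end{equation}
The inner sum is over the decompositions $\{3,\ldots,n\}=I_1\sqcup\cdots\sqcup I_\ell$ and the positive integers $k_i,k_i'$ with $\sum k_i=m_1+1$ and $\sum k'_i=m_2+1$. The recursion for Siegel-Veech constants in~\cite[Section 10]{CMSZ} says that $a+\eps d$ also satisfies~\eqref{rec}.

\begin{proof}[Proof of Theorem~\ref{th:identity}]
The argument is the same for $a$ and for $a+\eps d$. The case $m_1=0$ of~\eqref{rec} gives $a(0,\mu)=N(\mu)a(\mu)$, that is
\begin{equation}\label{string}
F_1=a(0)+\sum_kkt_kF_k .
\end{equation}
Put $Y(z)=z^{-1}+\sum_pF_{1p}z^p$. Then~\eqref{rec} becomes
$$
\sum_{k,l\geq 1}F_{kl}w^kz^l=-\log\Big(1-\sum_{k,l\geq 1}F_{1,k+l-1}w^kz^l\Big)=-\log\frac{Y(w)-Y(z)}{w^{-1}-z^{-1}} .
$$
Define the Faber polynomials $\Phi_k$ by $-\log\big(w(Y(w)-y)\big)=\sum_k\Phi_k(y)w^k/k$. Substituting $y=Y(z)$, we find
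$$
\Phi_k(Y)=z^{-k}+k\sum_lF_{kl}z^l .
$$
Differentiating~\eqref{string} gives $lF_l=F_{1l}-\sum_kkt_kF_{kl}$. Therefore
$$
X=Y-\sum_kt_k\Phi_k(Y),\qquad \partial_kX=\frac zk\,\frac{d}{dz}\Phi_k(Y).
$$
It follows that $\partial_k[z^0]X^i=\frac ik\Res X^{i-1}\Phi_k'(Y)\,dY=0$, because $\Res Y^r\,dY=0$ for all $r\geq 0$. So $[z^0]X^i$ equals its value at $t=0$. This value is $0$ for odd $i$ and is given by~\eqref{sau} for even $i$. The last claim follows from Lemma~\ref{lem:unique}.
\end{proof}

\subsection{Sums over trees}

Let $\beta_1,\beta_2,\ldots$ be indeterminates, and put $\beta_{i/2}=0$ for odd $i$.

\begin{definition}
A {\em decorated tree} of size $\ell$ is a tree $T$ with vertex set $\{1,\ldots,\ell\}$, together with positive integers $g_1,\ldots,g_\ell$ of sum $g$ and a decomposition $\{1,\ldots,n\}=I_1\sqcup\cdots\sqcup I_\ell$. The {\em twist} of an edge $e$ is
$$
p_e=-1+\sum_i\big(2g_i-|\mu_{I_i}|\big),
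$$
where $i$ runs over the component of $T\setminus e$ that contains the smaller endpoint of $e$. (The other component gives $-p_e$.) With $p^+=\max(p,0)$, we define
\begin{equation}\label{defA}
A(\mu)=\sum_{\ell=1}^g\frac{(-1)^{\ell-1}}{\ell!}\sum_{\text{size }\ell}\ \prod_ep_e^+\ \prod_{i=1}^\ell\big(2g_i-3+\deg(i)+\#I_i\big)!\;\beta_{g_i},
\end{equation}
where the inner sum is over decorated trees. We set $A(\mu)=0$ if $|\mu|$ is odd.
\end{definition}

For the rest of this section, $F$ and $X$ are formed with $A(\mu)$ in place of $a(\mu)$.

\begin{proposition}\label{pr:trees}
We have $[z^0]X^i=i!\,\beta_{i/2}$ for all $i\geq 1$. Moreover
\begin{equation}\label{deriv}
\frac{\partial A(\mu)}{\partial\beta_j}=\sum_{\ell\geq 0}\frac{(-1)^\ell}{\ell!}\sum\,(2j-3+\ell+\#I_0)!\prod_{i=1}^\ell p_i\,A(p_i-1,\mu_{I_i}).
\end{equation}
Here the inner sum is over $\{1,\ldots,n\}=I_0\sqcup\cdots\sqcup I_\ell$ and over positive $p_i$ such that the genera of the $\ell$ vectors $(p_i-1,\mu_{I_i})$ add up to $g-j$.
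\end{proposition}

\begin{proof}
Let $H_1=-[z^0]\log(zX)$ and $H_j=(2j-3)!\,[z^0]X^{2-2j}$ for $j\geq 2$. In both cases
$$
H_j=[z^{2-2j}]\sum_{r\geq 1}\frac{(2j-3+r)!}{r!}\Big(\sum_kt_kz^{1-k}-\sum_ppF_pz^{p+1}\Big)^r .
$$
Thus $H_j$ is the generating series of the right-hand sides of~\eqref{deriv}.

Remove the last vertex from a decorated tree, and replace each edge $e$ at this vertex by a zero of order $p_e-1$ at its other endpoint. This gives a collection of decorated trees with unchanged twists and vertex factors. Summing over the ways to distribute the labels among these trees, we get
\begin{equation}\label{HJ}
\mathcal EF=\sum_j\beta_jH_j,\qquad\text{where }\ \mathcal E=\sum_j\beta_j\frac{\partial}{\partial\beta_j}.
\end{equation}

Fix $i\geq 2$ and $j\geq 1$, and put $C_i=[z^0]X^i/i!$ (clearly $C_1=0$). Write
$$
f=\frac{X^{i-1}}{(i-1)!}=\sum_kf_kz^k,\qquad u=-(2j-2)!\,X^{1-2j}=\sum_ku_kz^k,
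$$
and define $\mathcal D_i=\sum_{k\geq 1}kf_{-k}\partial_k$ and $\mathcal D'_j=\sum_{l\geq 1}lu_{-l}\partial_l$. By the chain rule we have $\partial C_i/\partial\beta_j=\mathcal D_i(\partial F/\partial\beta_j)$, and
$$
\partial_kH_j=-u_k+\sum_llF_{kl}u_{-l},\qquad \partial_lC_i=-f_l+\sum_kkF_{kl}f_{-k}.
$$
The second derivatives of $F$ cancel in the following difference, and~\eqref{res} gives
\begin{equation}\label{comm}
\mathcal D_iH_j-\mathcal D'_jC_i=\sum_{k\geq 1}k(f_ku_{-k}-f_{-k}u_k)=\Res u\,df=\delta_{i,2j}.
\end{equation}
By~\eqref{HJ} and~\eqref{comm}, the series $G=C_i-\beta_{i/2}$ satisfies $\mathcal EG=\sum_j\beta_j\mathcal D'_jG$. It vanishes at $\beta=0$, since $X$ then contains only negative powers of $z$. By induction on the degree in $\beta$ we get $G=0$, which is the first claim.

Now~\eqref{comm} reads $\mathcal D_iH_j=\delta_{i,2j}=\mathcal D_i(\partial F/\partial\beta_j)$. We obtain~\eqref{deriv} by applying Lemma~\ref{lem:unique} to $\varphi_r=X^r$ and $Z=\sum_kkz^k\partial_k(H_j-\partial F/\partial\beta_j)$.
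\end{proof}

Theorem~\ref{th:identity} and Lemma~\ref{lem:unique} now give a closed formula.

\begin{corollary}\label{cor:trees}
The value of $A(\mu)$ at $\beta_j=b_j+\frac\eps2b_{j-1}$ is $a(\mu)+\eps d(\mu)$.
\end{corollary}

For example $A(3,1)=120\beta_3-24\beta_1\beta_2+\frac83\beta_1^3$. This gives the known values ${\rm Vol}(3,1)=16\pi^6/42525$ and $\ca(3,1)=63/(16\pi^2)$.

\subsection{A residue formula}

Let $\widehat\Lambda(x)=x\exp\big(-\sum_{j\geq 1}(2j-1)!\,\beta_jx^{-2j}\big)$.

\begin{lemma}\label{lem:residue}
For every $\nu=(m_2,\ldots,m_n)$ there is a polynomial $P(x,k)$ over $\Q[\beta]$ such that
$$
k^2A(k-1,\nu)=-[x^{-1}]\,\widehat\Lambda(x)^kP(x,k)\qquad\text{for all }k\geq 1.
$$
It has degree at most $|\nu|$ in $x$ and at most $n-1$ in $k$, and $P(-x,k)=(-1)^{|\nu|}P(x,k)$. If $\nu=\emptyset$ then $P=1$.
\end{lemma}

\begin{proof}
The substitution $x\mapsto X$ is an isomorphism from $\K((x^{-1}))[[t]]$ to $\mathcal R$, because it is one modulo the $t_k$. So we can write $\log(zX)=\sum_iy_iX^i$ with $y_i\in\K[[t]]$. For $i\geq 1$, formula~\eqref{res} gives
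$$
[z^0]X^i=\Res X^i\,d\log(zX)=i\,y_{-i}.
$$
By Proposition~\ref{pr:trees} we get $z^{-1}=\widehat\Lambda(X)e^{V(X)}$, where $V(x)=-\sum_{i\geq 0}y_ix^i$. Hence
$$
k^2F_k=k[z^k]X=\Res z^{-k}dX=-[x^{-1}]\,\widehat\Lambda(x)^ke^{kV(x)} .
$$
We take $P=\partial_{m_2+1}\cdots\partial_{m_n+1}e^{kV}|_{t=0}$. At $t=0$ we have $zX=1+O(z^2)$, so $V$ vanishes there. This bounds the degree in $k$. Finally give $z$, $x$, $t_l$ and $\beta_j$ the weights $-1$, $1$, $1-l$ and $2j$. Then $X$ has weight $1$ and $V$ has weight $0$. So $P$ has weight $|\nu|$, which implies the other claims.
\end{proof}

\section{Large genus asymptotics}\label{sec:asympt}

We change variables by $\eta_j=\frac12(2\pi)^{2j}\beta_j$. The value $\beta_j=b_j$ corresponds to $\eta_j=\sum_{m\geq 1}(-1)^{m-1}m^{-2j}$. Theorem~\ref{th:uniform} is a case of the following statement, where $\R[\eps]$ has the submultiplicative norm $|x+\eps y|=|x|+|y|$.

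\begin{proposition}\label{pr:general}
Let $\eta_j=\theta+\theta'4^{-j}+O(9^{-j})$ be a sequence in $\R[\eps]$. Define $v(\mu)=2(2\pi)^{2g}A(\mu)/(N-1)!$, and define $U_s(\mu)$ by~\eqref{defU}. Then $U_s=O\big(\binom{2g-3}{s}^{-1}\big)$ and
$$
\tfrac14v(\mu)=\theta\sum\nolimits_s^*U_s(\mu)+\theta'4^{-g}+O\big(g^{-1/2}4^{-g}\big).
$$
The implied constants depend only on the sequence $(\eta_j)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:uniform} assuming Proposition~\ref{pr:general}]
Apply Corollary~\ref{cor:trees} with $\eps/(2\pi^2)$ in place of $\eps$. It shows that the numbers $v(\mu)(1+2\eps\ca(\mu))$ come from the sequence $\frac12(2\pi)^{2j}b_j+\frac\eps2(2\pi)^{2j-2}b_{j-1}$. For this sequence $\theta=1+\eps$ and $\theta'=-1-4\eps$, and~\eqref{defU} becomes $U_s+\eps U'_s$. It remains to take the coefficients of $1$ and $\eps$.
\end{proof}

Below, $C$ denotes constants that depend only on $(\eta_j)$.

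\subsection{Sums of factorials}

We have $\sum_{u=0}^Mu!(M-u)!\leq 3M!$ and $\sum_{u=1}^{M-1}u!(M-u)!\leq 4(M-1)!$. By induction on $\ell$ it follows that
\begin{equation}\label{fact}
\sum_{\substack{u_1+\cdots+u_\ell=M\\ u_i\geq 0}}\prod_iu_i!\leq 3^\ell M!,\qquad \sum_{\substack{u_1+\cdots+u_\ell=M\\ u_i\geq 1}}\prod_iu_i!\leq 4^\ell(M-\ell+1)! .
\end{equation}
Uniformity in the number of zeros comes from the classical identity for P\'olya's urn.

\begin{lemma}\label{lem:urn}
Let $\alpha_1,\ldots,\alpha_\ell$ be positive integers with sum $\alpha$, and let $n\geq 0$. Then
$$
\sum_{I_1\sqcup\cdots\sqcup I_\ell=\{1,\ldots,n\}}\ \prod_i(\alpha_i-1+\#I_i)!=\frac{(\alpha-1+n)!}{(\alpha-1)!}\prod_i(\alpha_i-1)! .
$$
If a decomposition is drawn with probability proportional to its term, then any given index lies in $I_i$ with probability $\alpha_i/\alpha$.
\end{lemma}

\begin{proof}
Place the indices one at a time, starting with the given one. Adding an index to $I_i$ multiplies the term by $\alpha_i+\#I_i$. After $r$ steps these factors add up to $\alpha+r$.
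\end{proof}

\subsection{Bounds on the sum over trees}

We rewrite~\eqref{defA} as
\begin{equation}\label{vK}
\frac{v(\mu)}{4}=\sum_{\ell=1}^g\frac{(-2)^{\ell-1}}{\ell!}\sum_{g_1+\cdots+g_\ell=g}K(g_1,\ldots,g_\ell)\,\eta_{g_1}\cdots\eta_{g_\ell},
\end{equation}
where $K(g)=1$ and, with $\alpha_i=2g_i-2+\deg(i)$,
$$
K(g_1,\ldots,g_\ell)=\frac{1}{(N-1)!}\sum_{T,\,I_1,\ldots,I_\ell}\ \prod_ep_e^+\ \prod_i(\alpha_i-1+\#I_i)! .
$$

\begin{lemma}\label{lem:K}
For $\ell\geq 2$ we have
$$
0\leq K(g_1,\ldots,g_\ell)\leq\frac{4\ell\min_ig_i}{g}\cdot\frac{(2g)^{2\ell}}{(2g)!}\prod_i(2g_i-2)! .
$$
\end{lemma}

\begin{proof}
The $\alpha_i$ are positive and add up to $2g-2$, so Lemma~\ref{lem:urn} applies to the sum over the $I_i$. By Pr\"ufer's code, the trees $T$ correspond to the decompositions of $\{1,\ldots,\ell-2\}$ into $\ell$ sets, the $i$-th of size $\deg(i)-1$. So Lemma~\ref{lem:urn} also applies to the sum over $T$, with the parameters $2g_i-1$. We obtain
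$$
K=\frac{\prod_i(2g_i-2)!}{(2g-\ell-1)!}\;\mathbb E\prod_ep_e^+,
$$
where the decorated tree is drawn with probability proportional to $\prod_i(\alpha_i-1+\#I_i)!$.

Every twist is at most $2g$. Let $i$ be a vertex of smallest genus. The probability that $i$ is not a leaf is at most $(\ell-2)(2g_i-1)/(2g-\ell)\leq 2\ell g_i/g$. If $i$ is a leaf of $T$, with edge $e$, then $|p_e|\leq 2g_i-1+|\mu_{I_i}|$. Given such a $T$, the mean of $|\mu_{I_i}|$ is $\alpha_i=2g_i-1$. Hence
$$
\mathbb E\prod_ep_e^+\leq(2g)^{\ell-1}\Big(\frac{2\ell g_i}{g}+\frac{2g_i}{g}\Big).
$$
We conclude with $(2g)!\leq(2g)^{\ell+1}(2g-\ell-1)!$.
\end{proof}

\begin{lemma}\label{lem:rest}
The sum of the norms of all terms of~\eqref{vK} is $O(1)$. The terms with $\ell\geq 3$ and all $g_i\leq g/2$ contribute $O(g^{-1/2}4^{-g})$ to this sum.
\end{lemma}

\begin{proof}
We have $\ell\min g_i\leq g$ and $(2g)!/(2g-2\ell)!\geq(2g/e)^{2\ell}$. So Lemma~\ref{lem:K} and~\eqref{fact} give $\sum K\leq C^\ell$ for each $\ell$. This proves the first claim.

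For the second, put $u_i=2g_i-2$ and $w(u)=u!\,(e/g)^u$. Stirling's formula and Lemma~\ref{lem:K} give
$$
K\leq C^\ell g^{-3/2}4^{-g}\,\min_i(u_i+2)\prod_iw(u_i).
$$
For $u\geq 1$ we have $w(u)\leq e\sqrt u\,(u/g)^u$. The factor $(u/g)^u$ is at most $(2/3)^u$ if $u\leq 2g/3$, and at most $e^{-2(g-u)/3}$ if $2g/3\leq u\leq g$. Therefore
$$
\sum_{0\leq u\leq 2g/3}(u+2)w(u)\leq C,\qquad\sum_{0\leq u\leq g}w(u)\leq C\sqrt g .
$$
All $u_i$ are at most $g$, and all but the two largest are at most $2g/3$. Since $\ell\geq 3$, the minimum is attained among the latter. So the sum of $\min(u_i+2)\prod w(u_i)$ is at most $C^\ell g$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:general}]
Put $L=2g-3$, and let $U_{s,\ell}$ be the term of index $\ell$ in~\eqref{defU}. It vanishes unless $\ell\leq s$ and $s+\ell$ is even. The function $v$ is bounded by Lemma~\ref{lem:rest}, and $p_i\leq s_i$. We apply Lemma~\ref{lem:urn} with the parameters $2g-2-s,s_1,\ldots,s_\ell$, and then~\eqref{fact}. For $\ell\geq 1$ this gives
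\begin{equation}\label{Usl}
|U_{s,\ell}|\leq\frac{C^\ell}{\ell!}\,\frac{(L-s)!}{L!}\sum\prod_is_i!\leq\frac{(4C)^\ell}{\ell!}\,\frac{(L-s)!\,(s-\ell+1)!}{L!}.
\end{equation}
The bound on $U_s$ follows.

Now regard $v(\mu)$ as a polynomial in the $\eta_j$. In these variables~\eqref{deriv} reads
$$
\frac14\,\frac{\partial v(\mu)}{\partial\eta_j}=\sum_{s+\ell=2g-2j}U_{s,\ell}\qquad(j\geq g/2).
$$
The indices in each monomial of $v(\mu)$ add up to $g$. Consider the operator
$$
\sum_{j>g/2}\eta_j\frac{\partial}{\partial\eta_j}+\frac12\,\eta_{g/2}\frac{\partial}{\partial\eta_{g/2}},
$$
without its last term if $g$ is odd. It fixes $\eta_{g/2}^2$ and every monomial with an index larger than $g/2$. It multiplies the other monomials by $0$ or $1/2$, and these are the monomials estimated in Lemma~\ref{lem:rest}. Hence
\begin{equation}\label{almost}
\frac{v(\mu)}{4}=\sum_{s+\ell<g}\eta_{g-(s+\ell)/2}\,U_{s,\ell}+\frac12\sum_{s+\ell=g}\eta_{g/2}\,U_{s,\ell}+O\big(g^{-1/2}4^{-g}\big).
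\end{equation}

The term $s=0$ is $\eta_g=\theta+\theta'4^{-g}+O(9^{-g})$. In the other terms we replace $\eta_j$ by $\theta$. By~\eqref{Usl} the error is at most
$$
C4^{-g}\sum_{s=1}^{g-1}2^s\binom Ls^{-1}=O\big(g^{-1}4^{-g}\big).
$$
Indeed the summand is log-convex in $s$, so it is $O(g^{-2})$ for $2\leq s\leq g-1$.

It remains to compare the weights $0$, $\frac12$ or $1$ of $U_{s,\ell}$ in~\eqref{almost} and in $\sum_s^*U_s$. They agree unless $\ell\geq 2$ and $g-\ell\leq s\leq g-1$. In that range $\ell\leq s$ forces $s\geq g/2$, so $\binom{L}{g-1}\leq 3^\ell\binom Ls$. Then~\eqref{Usl} gives
$$
|U_{s,\ell}|\leq\frac{C^\ell}{\ell!\,g}\binom{L}{g-1}^{-1}.
$$
There are at most $\ell$ such values of $s$, so these terms add up to $O(g^{-1/2}4^{-g})$.
\end{proof}

\subsection{Growth of the coefficients}

\begin{proof}[Proof of Theorem~\ref{th:diverge}]
Here constants may depend on $\nu$. If $s$ is fixed and $g$ is large, the condition $p_i>0$ keeps the first zero out of the sets $I_i$. We collect the terms of~\eqref{defU} according to $\sigma=\sum N_i$, which lies between $s$ and $s+n-1$. Theorem~\ref{th:uniform} gives an asymptotic expansion
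$$
\frac{v(\mu)}{4}\sim 1+\sum_{\sigma\geq 1}\frac{E_\sigma(\nu)}{(N-1)\cdots(N-\sigma)},\qquad E_\sigma(\nu)\in\Q[\pi^2].
$$
By~\eqref{fact}, the terms with $\ell\geq 2$ contribute $O((\sigma-1)!)$ to $E_\sigma(\nu)$. For large $\sigma$, the terms with $\ell=1$ are indexed by the sets $I\subset\{2,\ldots,n\}$ such that $\sigma-\#I$ is odd. Each of them equals $-2\,\sigma!+O((\sigma-1)!)$, because $v=4+O(1/g)$. Therefore
\begin{equation}\label{Esigma}
E_\sigma(\nu)=-\big(2^{n-1}-(-1)^\sigma\delta_{n,1}\big)\,\sigma!+O\big((\sigma-1)!\big).
\end{equation}
For large $g$, the beta integral gives
$$
\frac{1}{(N-1)\cdots(N-\sigma)}=\int_0^\infty e^{-g\zeta}\,\frac{e^{(3-n)\zeta/2}}{2}\,\frac{(e^{\zeta/2}-1)^{\sigma-1}}{(\sigma-1)!}\,d\zeta .
$$
We thus have an identity of power series
$$
\sum_{r\geq 1}c_r(\pi^2)\frac{\zeta^{r-1}}{(r-1)!}=\frac{e^{(3-n)\zeta/2}}{2}\Big(-\frac{2^{n-1}}{(2-e^{\zeta/2})^2}-\delta_{n,1}e^{-\zeta}+\rho(\zeta)\Big),
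$$
where $\rho$ comes from the error in~\eqref{Esigma}. The series $e^{\zeta/2}-1$ has non-negative coefficients. So the coefficients of $\rho$ are dominated by those of $C/(2-e^{\zeta/2})$, which are $O((\log 4)^{-r})$. The rest of the right-hand side is meromorphic. Its pole nearest to the origin is at $\log 4$, with leading term $-2(\zeta-\log 4)^{-2}$. This gives the estimate for $c_r(\pi^2)$.

The same argument applies to $v(1+2\eps\ca)$. It gives
$$
\tfrac14v(1+2\eps\ca)\sim(1+\eps)\sum_r\big(c_r(\pi^2)+\eps\dot c_r\big)g^{-r},
$$
where $\dot c_0=0$ and $\dot c_r$ satisfies the same estimate as $c_r(\pi^2)$. Hence $2\ca-1$ is asymptotic to the quotient of $\sum\dot c_rg^{-r}$ by $\sum c_r(\pi^2)g^{-r}$. We expand this quotient as a geometric series. By~\eqref{fact}, its $r$-th coefficient is $\dot c_r+O\big((r-1)!(\log 4)^{-r}\big)$.
\end{proof}

\begin{remark}
For $\mu=(2g-2)$ and large odd $s$, formula~\eqref{Esigma} gives $U_s\sim-2\binom{2g-2}{s}^{-1}$. So the bound on $U_s$ in Theorem~\ref{th:uniform} is attained.
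\end{remark}

\section{Summation of the large genus expansion}\label{sec:sum}

In this section $\mu$ is as in~\eqref{family}, $D=|\nu|$, and $\beta_j=b_j$. The polynomial $P$ of Lemma~\ref{lem:residue} then has rational coefficients.

\subsection{An integral representation}

Let
$$
\Lambda(x)=-i\,e^{\psi(1/2+ix)},\qquad\widetilde\Lambda(x)=\overline{\Lambda(\bar x)}=i\,e^{\psi(1/2-ix)},\qquad q=e^{-2\pi x}.
$$
Stirling's series is $\psi(\frac12+y)\sim\log y-\sum_j B_{2j}(\frac12)y^{-2j}/(2j)$, and the Bernoulli polynomials satisfy $B_{2j}(\frac12)=(-1)^j(2j)!\,b_j$. So $\widehat\Lambda$ is the asymptotic expansion of $\Lambda$ in the closed lower half-plane, and of $\widetilde\Lambda$ in the closed upper half-plane. The reflection formula for $\psi$ gives $\widetilde\Lambda=\Lambda e^{2\pi iq/(1+q)}$. Hence, for $\re x>0$,
\begin{equation}\label{jump}
\widetilde\Lambda^k-\Lambda^k=\Lambda^k\big(e^{2\pi ikq/(1+q)}-1\big)=2\pi ik\,\Lambda^k\sum_{j\geq 1}\kappa_j(k)\,q^j .
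\end{equation}
Let $\cL$ be the half-line $\frac i2+e^{-i\pi/4}\R_{>0}$.

\begin{proposition}\label{pr:integral}
We have
$$
k^2a(\mu)=\frac{1}{2\pi i}\int_\R(\widetilde\Lambda^k-\Lambda^k)P\,dx=\frac1\pi\im\int_{\cL}(\widetilde\Lambda^k-\Lambda^k)P\,dx .
$$
\end{proposition}

\begin{proof}
Integrate $\Lambda^kP$ over the lower half of a large circle and $\widetilde\Lambda^kP$ over the upper half. The sum tends to $2\pi i[x^{-1}]\widehat\Lambda^kP$ as the radius grows. Both half-circles can be moved to the real axis. So the first equality follows from Lemma~\ref{lem:residue}.

The integrand $h$ is holomorphic in $\{|\im x|<1/2\}\cup\{\re x\neq 0\}$. By~\eqref{jump} it decays exponentially for $|\arg x|\leq\pi/4$. It is bounded near $i/2$ in the half-plane $\im x<1/2$, because $\psi(y)=-1/y+O(1)$ near $0$. Finally $h(-\bar x)=-\overline{h(x)}$, since $k+D$ is odd. We may therefore replace $\R$ by the union of $\cL$ and its mirror image, and the latter contributes $-\overline{\int_\cL h\,dx}$.
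\end{proof}

On the real axis we have $\Lambda=e^{\re\psi(1/2+ix)}e^{-i\pi q/(1+q)}$. So the case $P=1$ is~\eqref{intmin}.

\subsection{Convergence}

For $j\geq 1$ we define
\begin{equation}\label{defW}
W_j=\frac{(2\pi j)^{2g}}{k\,(N-1)!}\int_\cL\Lambda^kP\,e^{-2\pi jx}dx .
\end{equation}

\begin{proposition}\label{pr:conv}
With these numbers $W_j$, formula~\eqref{exact} holds and its series converges absolutely. For fixed $\nu$ and $J$, the terms with $j>J$ add up to $O(g^J(J+1)^{-2g})$.
\end{proposition}

\begin{proof}
We insert~\eqref{jump} in Proposition~\ref{pr:integral}, and we must justify integration term by term. By~\eqref{jump}, $(-1)^j2\pi ik\,\kappa_j(k)$ is the value at $2\pi ik$ of the Laguerre polynomial $L_j^{(-1)}$. Perron's formula~\cite[Theorem 8.22.3]{Sze} gives $L_j^{(\alpha)}(y)=O\big(j^{\alpha/2-1/4}e^{2\re\sqrt{-jy}}\big)$ for fixed real $\alpha$ and fixed $y\notin[0,\infty)$. So for fixed $k$,
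$$
\kappa_j(k)=O\big(j^{-3/4}e^{2\sqrt{\pi kj}}\big).
$$
At the point $x=\frac i2+re^{-i\pi/4}$ we have $\frac12+ix=re^{i\pi/4}$, hence $|\Lambda(x)|\leq C(1+r)e^{-1/(\sqrt2\,r)}$. By Laplace's method,
$$
\int_\cL|\Lambda^kPq^j|\,|dx|\leq C_\mu\int_0^\infty(1+r)^{2g}e^{-k/(\sqrt2\,r)-\sqrt2\pi jr}dr=O\big(j^{-3/4}e^{-2\sqrt{\pi kj}}\big).
$$
The two exponentials cancel, and the product of the two bounds is $O(j^{-3/2})$. This proves~\eqref{exact} and the absolute convergence.

The sum of the terms with $j>J$ in the series of~\eqref{exact} equals
$$
\frac{(2\pi)^{2g}}{2\pi ik^2(N-1)!}\int_\cL\Lambda^kP\,R_J(q)\,dx,
$$
where $R_J$ is $e^{2\pi ikq/(1+q)}$ minus its Taylor polynomial of degree $J$ in $q$. We move $\cL$ to $[\frac i2,0]\cup[0,\infty)$. On the first segment $\Lambda$ and $\widetilde\Lambda$ are bounded, so it contributes $O(C^g/(N-1)!)$. On the second we have $0<q\leq 1$, and Taylor's theorem gives $R_J=O(k^{J+1}q^{J+1})$. There we also have $|\Lambda|\leq x+C$ and $|P|\leq Ck^{n-1}(x+C)^D$. So the integral over $[0,\infty)$ is
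$$
O\big(k^{J+n}(2g-1)!\,(2\pi(J+1))^{-2g}\big).
$$
The claim follows, since $(N-1)!$ is comparable to $k^{n-2}(2g-1)!$.
\end{proof}

\subsection{Identification of the terms with Borel sums}

We will take $\Lambda$ as the variable of integration in~\eqref{defW}.

\begin{lemma}\label{lem:inverse}
There is a continuous function $\chi$ on $\{\im w\leq 0\}$, holomorphic in the interior, with the following properties.
\begin{itemize}
\item We have $\chi(0)=i/2$. For $w\neq 0$ we have $\im\chi(w)<1/2$ and $\Lambda(\chi(w))=w$.
\item At infinity, $\chi$ has the asymptotic expansion $\widehat\Lambda^{-1}(w)\in w+w^{-1}\Q[[w^{-2}]]$.
\item For real $w\to\pm\infty$ we have $\im\chi(w)=O(|w|e^{-2\pi|w|})$.
\end{itemize}
\end{lemma}

\begin{proof}
In the open first quadrant, $\psi'(y)=\sum_{m\geq 0}(y+m)^{-2}$ has negative imaginary part. Since the quadrant is convex, $\psi$ is injective on it. Moreover $\im\psi(y)$ has the sign of $\im y$, and $\psi$ is increasing on $\R_{>0}$. So $\psi$ is injective on $\{\re y>0\}$.

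In this half-plane $\psi(y)\to\infty$ as $y\to 0$ or $y\to\infty$. So every boundary point of the image is a value $\psi(iu)$ with $u\in\R\setminus\{0\}$. We have
$$
|\im\psi(iu)|=\frac{1}{2|u|}+\frac\pi2\coth\pi|u|>\frac\pi2 .
$$
The image therefore contains the strip $\{|\im y|\leq\pi/2\}$, and we can define $\chi$ by $\frac12+i\chi(w)=\psi^{-1}(\log(iw))$.

In the right half-plane, $\re\psi(y)\to-\infty$ forces $y\to 0$, and $\re\psi(y)\to+\infty$ forces $y\to\infty$. This gives continuity at $0$, and allows us to invert the expansion of $\Lambda$ at infinity. For real $w$ we have $\widetilde\Lambda(\bar\chi)=w=\Lambda(\chi)$. As $w\to+\infty$, formula~\eqref{jump} gives $\Lambda(\bar\chi)-\Lambda(\chi)=O(we^{-2\pi w})$, while $\Lambda'\to 1$ on the segment $[\chi,\bar\chi]$. This bounds $\im\chi$. The case $w\to-\infty$ follows from $\chi(-\bar w)=-\overline{\chi(w)}$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{th:exact}]
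Put $\omega=2\pi j$ and $Q=\sum_{r\geq 0}\omega^{-r-1}\partial_x^rP$, so that $\partial_x(Qe^{-\omega x})=-Pe^{-\omega x}$. We move $\cL$ to the path $\chi(e^{-i\pi/4}\R_{>0})$ and integrate by parts:
$$
W_j=\frac{\omega^{2g}}{(N-1)!}\int_0^{e^{-i\pi/4}\infty}w^{k-1}e^{-\omega w}f(w)\,dw,\qquad f(w)=Q(\chi(w),k)\,e^{-\omega(\chi(w)-w)}.
$$
The function $f$ is a polynomial of degree at most $n-1$ in $k$. By Lemma~\ref{lem:inverse} it has an asymptotic expansion $\sum_{r\leq D}f_rw^r$ with $f_r\in\Q[k,\omega^{\pm1}]$. On the real axis, $\im f(u)=O(|u|^{D+1}e^{-2\pi|u|})$ at infinity. Cauchy's formula for $f$ and its reflection gives, for $\im w<0$,
$$
f(w)=\sum_{r=0}^Df_rw^r+\frac1\pi\int_\R\frac{\im f(u)}{w-u}\,du,\qquad\text{hence}\quad\frac1\pi\int_\R u^r\im f(u)\,du=f_{-r-1}.
$$
We insert $1/(w-u)=i\omega\int_0^\infty e^{-i\omega\tau(w-u)}d\tau$. Fubini's theorem applies because $k\geq 2$, and we find
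\begin{equation}\label{laplace}
W_j=\frac{\omega^{D+1}\,\Gamma(k)}{\Gamma(k+D+n-1)}\bigg(\sum_{r=0}^D\frac{f_r}{\omega^r}\frac{\Gamma(k+r)}{\Gamma(k)}+\int_0^\infty\frac{\phi(\tau)\,d\tau}{(1+i\tau)^k}\bigg),
\end{equation}
where $\phi(\tau)=\frac{i\omega}{\pi}\int_\R e^{i\omega\tau u}\im f(u)\,du$. The function $\phi$ is bounded on $\R$ and holomorphic for $|\im\tau|<1/j$. Its Taylor series is $i\sum_rf_{-r-1}\omega^{r+1}(i\tau)^r/r!$.

Let $\mathcal B$ be the space of functions of $k\geq 2$ of the form $c+\int e^{-k\sigma}h(\sigma)d\sigma$. Here the integral is along the path $\sigma=\log(1+i\tau)$, and $h$ is holomorphic near this path and $O(|e^\sigma|)$ on it. For $m\geq 0$, the space $\mathcal B$ is stable under division by $k+m$. Indeed, by integration by parts, this operation replaces $c$ by $0$ and $h$ by
$$
e^{-m\sigma}\Big(c+\int_0^\sigma e^{m\sigma'}h(\sigma')d\sigma'\Big).
$$
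We expand $\phi$ in powers of $k$. Then~\eqref{laplace} is a sum of elements of $\mathcal B$ multiplied by rational functions of $k$. These rational functions are bounded at infinity, and their poles are simple and lie at non-positive integers. Hence $W_j\in\mathcal B$.

Substituting $k=2g-1-D$ and $\zeta=2\sigma$, we see that $W_j$ is the Borel sum of a series $\sum_rC_r(\omega)g^{-r}$. The computation shows that each $C_r$ is a Laurent polynomial with rational coefficients that does not depend on $j$. By Watson's lemma (replace a short initial arc of $\gamma$ by its chord), this series is the asymptotic expansion of $W_j$.

Proposition~\ref{pr:conv} with $J=1$ gives $v(\mu)/4=\re W_1+O(g4^{-g})$. Thus $C_r(2\pi)=c_r(\pi^2)$. Since $\pi$ is transcendental, it follows that $C_r(2\pi j)=c_r(j^2\pi^2)$ for all $j$. Together with Proposition~\ref{pr:conv}, this proves the theorem.
\end{proof}

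\subsection{Siegel-Veech constants and connected components}\label{sec:compl}

Let $P+\eps\dot P$ be the polynomial of Lemma~\ref{lem:residue} at $\beta_j=b_j+\frac\eps2b_{j-1}$.

\begin{proposition}
We have the absolutely convergent series
$$
d(\mu)=\frac2k\re\sum_{j\geq 1}\int_\cL\Lambda^k\Big(\kappa_j(k)\big(\dot P-\tfrac k2\psi''(\tfrac12-ix)P\big)-2(-1)^j\pi^2j^2P\Big)e^{-2\pi jx}dx .
$$
\end{proposition}

\begin{proof}
This choice of $\beta_j$ adds $\frac\eps2(\log\widehat\Lambda)''$ to $\log\widehat\Lambda$. By Lemma~\ref{lem:residue},
$$
k^2d(\mu)=-[x^{-1}]\,\widehat\Lambda^k\big(\dot P+\tfrac k2(\log\widehat\Lambda)''P\big).
$$
The proof of Proposition~\ref{pr:integral} applies, with the integrand
$$
(\widetilde\Lambda^k-\Lambda^k)\big(\dot P+\tfrac k2(\log\widetilde\Lambda)''P\big)+\pi ik\,\Lambda^kP\,\frac{d^2}{dx^2}\frac{q}{1+q}.
$$
The function $(\log\widetilde\Lambda)''=-\psi''(\frac12-ix)$ is bounded on $\cL$. So we can expand in $q$ and integrate term by term, as in Proposition~\ref{pr:conv}.
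\end{proof}

The connected components of a stratum are distinguished by hyperellipticity and spin parity~\cite{KZ}, and the hyperelliptic volumes are known in closed form~\cite{AEZ}. So it remains to treat the parity. Suppose that all $m_i$ are even, and put $v^\pm=2^g(v^{\rm even}-v^{\rm odd})$, where hyperelliptic components are counted with their parity. We define $a^\pm$ and $U_s^\pm$ from $v^\pm$ as before.

By~\cite[Section 6]{CMSZ} and~\cite{CoMZ} (see also~\cite{BPV}), $a^\pm$ satisfies~\eqref{rec}. It also satisfies~\eqref{sau} at $\eps=0$, with $b_g$ replaced by $b_g^\pm=-2(2\pi)^{-2g}\sum_{m\geq 1}m^{-2g}$. Let $P_\pm$ be the polynomial of Lemma~\ref{lem:residue} at $\beta_j=b_j^\pm$, and let $\Lambda_\pm(x)=-i\exp\big(\psi(ix)+\frac{1}{2ix}\big)$.

\begin{proposition}
Uniformly in $\mu$ we have $\frac14v^\pm(\mu)=-\sum_s^*U^\pm_s(\mu)-4^{-g}+O(g^{-1/2}4^{-g})$. Moreover we have the absolutely convergent series
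$$
a^\pm(\mu)=-\frac{1}{k^2}\Res_{x=0}\Lambda_\pm^kP_\pm\,dx+\frac2k\re\sum_{j\geq 1}(-1)^j\kappa_j(k)\int_{\frac i2+\cL}\Lambda_\pm^kP_\pm\,e^{-2\pi jx}dx .
$$
\end{proposition}

\begin{proof}
The proof of Theorem~\ref{th:identity} applies with only the variables $t_l$ of odd index, since $Y$ and the corresponding $\Phi_l(Y)$ are then odd in $z$. By Lemma~\ref{lem:unique}, $a^\pm(\mu)$ is the value of $A(\mu)$ at $\beta_j=b_j^\pm$. The first claim is thus Proposition~\ref{pr:general} with $\theta=\theta'=-1$.

For these $\beta_j$, Stirling's series shows that $\widehat\Lambda$ is the asymptotic expansion of $\Lambda_\pm$. Formula~\eqref{jump} holds for $\Lambda_\pm$ with $-q$ in place of $q$. We argue as in Proposition~\ref{pr:integral}, but we move both half-circles to a path through the pole $x=i$ of $\psi(ix)$. The lower half-circle crosses the isolated singularity $x=0$, which produces the residue. The function $\Lambda_\pm$ satisfies on $\frac i2+\cL$ the same bound as $\Lambda$ on $\cL$. So the proof of convergence in Proposition~\ref{pr:conv} is unchanged.
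\end{proof}

\end{document}
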